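\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\val{{\rm val}}
\def\Sel{{\rm Sel}}
\def\End{{\rm End}}

\DeclareFontEncoding{OT2}{}{}
\DeclareTextFontCommand{\textcyr}{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont}
\newcommand{\Sha}{\textcyr{Sh}}

\title{Simple Jacobians of every rank over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=15pt
\maketitle

\begin{abstract}
\noindent
Abelian varieties of large rank are easy to construct, but their exact rank is
usually out of reach. We use line arrangements to build pencils of hyperelliptic
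curves with any prescribed number of independent sections, and we find members
whose 2-Selmer group is generated by these sections and the 2-torsion. It follows
that, over any number field, every non-negative integer is the rank of an
absolutely simple Jacobian of each sufficiently large dimension. The result is
unconditional.
\end{abstract}

\section{Introduction}

This paper determines which integers occur as ranks of absolutely simple abelian
varieties over a given number field $k$: all non-negative integers do.

For small ranks this is known. Over an arbitrary $k$, elliptic curves of rank 0
were found by Mazur and Rubin \cite{MR}, and elliptic curves of rank 1 by Koymans
and Pagano \cite{KP2} and by Zywina \cite{Z1}. Zywina then reached all ranks up
to 4 in \cite{Z2}. Koymans and Morgan \cite{KM} constructed absolutely simple
Jacobians of rank 1 in every dimension. Products of these varieties have
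arbitrary rank, but are not simple. There are also classical constructions of
Jacobians with many independent points, see \cite{Sh}, but they bound the rank
only from below. We do not know of an earlier construction of absolutely simple
abelian varieties of every rank, even for $k=\Q$.

\medskip

\noindent{\bf Theorem A}
{\em Let $k$ be a number field, and let $r\geq 0$ and $g\geq\max(2,3r^3)$ be
integers. There are infinitely many hyperelliptic curves of genus $g$ over $k$
whose Jacobians $J$ are pairwise non-isogenous over $\bar k$ and satisfy
$${\rm rk}\,J(k)=r,\qquad \Sha(J)[2]=0,\qquad \End(J_{\bar k})=\Z.$$
In particular, these Jacobians are absolutely simple.}

\medskip

The curves are members of one pencil. By Silverman's specialisation theorem
\cite{Sil}, in a pencil of abelian varieties without a constant part all but
finitely many rational fibres have rank at least the generic rank. It is usually
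not known whether equality holds infinitely often. Our pencils have arbitrarily
large generic rank, and equality holds on a set which is dense at all places
simultaneously.

\medskip

\noindent{\bf Theorem B}
{\em Let $k$, $r$ and $g$ be as in Theorem A. There is a hyperelliptic curve of
genus $g$ over $\Q(t)$ whose Jacobian $J$ has rank $r$ over $k(t)$, and for which
the set of $t_0\in k$ with
$${\rm rk}\,J_{t_0}(k)=r,\qquad \Sha(J_{t_0})[2]=0,\qquad
\End((J_{t_0})_{\bar k})=\Z$$
is dense in $\prod_v k_v$ for the product topology.}

\medskip

The pencils have the equation
\begin{equation}
y^2=\prod_{i=1}^{2g+2}\big(t-h_i(x)\big),\label{pencil}
\end{equation}
where the $h_i$ are polynomials of degree 1. The total space is thus a double
plane branched along an arrangement of lines. If every value $h_i(x_0)$ occurs an
even number of times, then $x=x_0$ gives a section. We arrange this for $r$
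values of $x_0$ by means of the switching components of discrete tomography, in
the polynomial form due to Hajdu and Tijdeman \cite{HT}. Such an arrangement is
very special, and could have unwanted Selmer classes in all its fibres. To exclude
them we superimpose three switching components in general relative position. The
sections survive, and the crossings between different components impose enough
conditions to remove every other class.

The descent follows the method of Swinnerton-Dyer \cite{SD, CSS}. One chooses the
parameter so that each singular fibre contributes just one unknown prime of bad
reduction, and one cuts down the Selmer group with auxiliary primes. The singular
fibres of (\ref{pencil}) lie over rational points. Hence, as in \cite{HSW},
Schinzel's hypothesis can be replaced by the theorem of Green, Tao and Ziegler,
which Kai \cite{Kai} has extended to number fields. The idea of combining Kai's
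theorem with a descent in a family that has a built-in point is due to Koymans
and Pagano \cite{KP1}. For pencils of curves of genus 1 see also \cite{Z2} and
\cite{CS}. To show that our auxiliary primes create no new Selmer classes we use
the reciprocity argument of Mazur and Rubin \cite{MR}, which Harpaz and
Skorobogatov \cite{HS} brought into Swinnerton-Dyer's method.

Our results say nothing about the boundedness of ranks in a fixed dimension, and
we do not expect the bound $3r^3$ to be optimal.

Section \ref{main} contains a general statement on Selmer groups in pencils,
Theorem \ref{t:main}, and the deduction of Theorems A and B. The arrangements are
constructed in Section \ref{lines}. The local conditions are computed in Section
\ref{local}, and the auxiliary primes are chosen in Section \ref{aux}. Theorem
\ref{t:main} is proved in Section \ref{proof}.

\section{Main results}\label{main}

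Let $g\geq 2$ and $I=\{1,\ldots,2g+2\}$. Let $M$ be the space of vectors of even
weight in $\F_2^I$, taken modulo $(1,\ldots,1)$. For a field $F$ of
characteristic zero put
$$H(F)=M\otimes F^*/F^{*2}=
\Big\{\delta\in(F^*/F^{*2})^I\ \Big|\ \prod_i\delta_i=1\Big\}\Big/F^*,$$
where $F^*$ is mapped diagonally. For $a\in F^*$ and $z\in\F_2^I$ we write $a^z$
for the vector $(a^{z_i})_{i\in I}$.

We recall the 2-descent on the Jacobian $J$ of a curve
\begin{equation}
C:\quad y^2=d\prod_{i\in I}(x-e_i),\label{curve}
\end{equation}
where $d\in F^*$ and the $e_i\in F$ are distinct; see \cite{PS}. Let
$Q_i=(e_i,0)$. We identify $J[2]$ with $M$ by sending $Q_i-Q_j$ to the indicator
vector of $\{i,j\}$. Then the Weil pairing is the dot product, and
${\rm H}^1(F,J[2])=H(F)$. For a closed point $P=(x,y)$ of the affine curve with
$y\neq 0$ put
$$\kappa(P)=\big({\rm N}_{F(P)/F}(x-e_l)\big)_{l\in I}\ \in\ (F^*/F^{*2})^I.$$
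For the Weierstra{\ss} points put
$$\kappa(Q_i)_l=e_i-e_l\quad(l\neq i),\qquad
\kappa(Q_i)_i=d\prod_{l\neq i}(e_i-e_l).$$
If $P$ is an $F$-point of either kind, the product of the entries of $\kappa(P)$
is $d$. Extend $\kappa$ multiplicatively to divisors. On divisors of degree zero
it induces the Kummer map $J(F)/2\hookrightarrow H(F)$.

\medskip

Now let $k$ be a number field and $d\in k^*$. Let $e_i(t)\in k[t]$, $i\in I$, be
polynomials of degree at most 1 whose coefficients of $t$ are distinct. Let $C$
be the curve (\ref{curve}) over $k(t)$, with Jacobian $J$. The roots of the
polynomials $e_i-e_j$, $i\neq j$, form a finite set $\Sigma\subset k$. For
$\tau\in\Sigma$ the non-empty fibres of the map $i\mapsto e_i(\tau)$ are called
the {\em clusters} at $\tau$. We say that $\tau$ is {\em nodal with pair}
$\{i,j\}$ if $\{i,j\}$ is the only cluster with more than one element. We shall
need two conditions:

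\smallskip

{\bf (a)} at each $\tau\in\Sigma$ some cluster has exactly one element;

{\bf (b)} the pairs of the nodal points are the edges of a connected graph with
vertex set $I$.

\smallskip

Let $Z$ be the cluster at $\tau$ containing $i$. Let $z_\tau(i)\in\F_2^I$ be the
indicator vector of $Z$ if $|Z|$ is even, and of $Z\setminus\{i\}$ if $|Z|$ is
odd. Let $R_\tau$ be the span of the $z_\tau(i)$, $i\in I$. Its elements have
even weight and vanish on the clusters with one element. Under (a) we can
therefore also view $R_\tau$ as a subspace of $M$.

Let $\cG\subset(k(t)^*/k(t)^{*2})^I$ be the group of vectors
\begin{equation}
\delta=c\prod_{\tau\in\Sigma}(t-\tau)^{n_\tau},\qquad
c\in(k^*/k^{*2})^I,\quad n_\tau=n_\tau(\delta)\in R_\tau.\label{delta}
\end{equation}
For example, $\kappa(Q_i)\in\cG$ and $n_\tau(\kappa(Q_i))=z_\tau(i)$. Suppose that
$\tau$ is nodal with pair $\{i,j\}$. Then $\delta_i\delta_j$ has even order at
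$\tau$, so it has a value at $\tau$ in $k^*/k^{*2}$. Define a homomorphism
$\rho_\tau:\cG\to k^*/k^{*2}$ by
\begin{equation}
\rho_\tau(\delta)=(\delta_i\delta_j)(\tau)\cdot
\Big(d\prod_{l\neq i,j}\big(e_i(\tau)-e_l(\tau)\big)\Big)^{(n_\tau)_i}.
\label{rho}
\end{equation}
It is immediate that $\rho_\tau(\kappa(Q_l))=1$ for every $l\in I$. Put
$$\cS=\Big\{\delta\in\cG\ \Big|\ \prod_i\delta_i=1,\ \
\rho_\tau(\delta)=1\ \text{for all nodal}\ \tau\Big\}.$$
We write $\Sel$ for the 2-Selmer group.

\begin{theo}\label{t:main}
Assume (a) and (b). Let $S$ be a finite set of places of $k$, and let
$U_v\subset k_v$ be a non-empty open set for each $v\in S$. Then there is a
$t_0\in k\setminus\Sigma$, lying in every $U_v$, with the following properties.

\smallskip

\noindent{\rm (i)} Each element of $\Sel(J_{t_0})\subset H(k)$ is the class of
$\delta(t_0)$ for some $\delta\in\cS$.

\noindent{\rm (ii)} For each $\tau\in\Sigma$ there is a prime $\p_\tau\notin S$
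at which $t_0-\tau$ has valuation $1$ and $t_0-\tau'$ is a unit for all other
$\tau'\in\Sigma$.

\noindent{\rm (iii)} We have $\End((J_{t_0})_{\bar k})=\Z$. If $\tau$ is nodal,
then $J_{t_0}$ has semistable reduction of toric rank $1$ at $\p_\tau$.
\end{theo}

\noindent{\bf Remarks} 1. The group $\cS$ is the analogue of the kernel in
Condition (D) of \cite{CSS}.

\smallskip

\noindent 2. There is no parity hypothesis. The number of auxiliary primes used
in the proof depends on the sets $U_v$.

\medskip

The next statement is proved in Section \ref{lines}.

\begin{prop}\label{p:family}
Let $r\geq 0$ and $g\geq\max(2,3r^3)$. There are $d\in\Q^*$ and $e_i\in\Q[t]$ as
above, satisfying (a) and (b), and points $P_1,\ldots,P_r\in C(\Q(t))$ with
constant $x$-coordinates and $\kappa(P_j)\in\cG$, such that the group $\Lambda$ of
divisors of degree zero supported on the $Q_i$ and the $P_j$ has these
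properties.

\smallskip

\noindent{\rm (1)} Each element of $\cS$ is the product of an element of
$\kappa(\Lambda)$ and a vector $(c,\ldots,c)$ with $c\in k^*$.

\noindent{\rm (2)} The image of $\kappa(\Lambda)$ under
$(n_\tau)_{\tau\in\Sigma}:\cG\to\bigoplus_\tau R_\tau$ has dimension at least
$2g+r$.
\end{prop}

\noindent{\em Proof of Theorem B.} Take the curve of Proposition \ref{p:family},
and let $S$ and $(U_v)_{v\in S}$ be given. Enlarge $S$ so that, for each of the
vectors $\kappa(Q_i)$ and $\kappa(P_j)$, the entries of $c$ in (\ref{delta}) are
$S$-units. Let $t_0$ be as in Theorem \ref{t:main}.

By (i) and (1), the group $\Sel(J_{t_0})$ is the Kummer image of the subgroup of
$J_{t_0}(k)$ generated by the 2-torsion and the $r$ classes $P_j-Q_1$. Hence
$\Sha(J_{t_0})[2]=0$ and $\dim J_{t_0}(k)/2\leq 2g+r$. By (ii), for
$\delta\in\kappa(\Lambda)$ the valuation of $\delta(t_0)$ at $\p_\tau$ is
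$n_\tau(\delta)\in R_\tau\subset M$. So (2) gives the opposite inequality. As all
the 2-torsion is rational, $J_{t_0}(k)$ has rank $r$, and the classes $P_j-Q_1$
are independent in it. Together with (iii) this proves the density statement.

It also shows that $J(k(t))$ has rank at least $r$. Endomorphisms specialise
injectively, so $J$ is absolutely simple. It has semistable bad reduction at the
nodal points, so it has no constant part over $\bar k(t)$. By
\cite[Thm. C]{Sil} the map $J(k(t))\to J_{t_0}(k)$ is injective for all but
finitely many $t_0\in k$. Thus $J(k(t))$ has rank $r$. $\Box$

\medskip

\noindent{\em Proof of Theorem A.} Repeat the preceding construction, each time
including in $S$ the primes of bad reduction of the Jacobians already found. By
(iii), the new Jacobian fails to have potentially good reduction at a prime
outside $S$. Hence it is not isogenous over $\bar k$ to any of the earlier ones.
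$\Box$

\section{Arrangements of lines}\label{lines}

A {\em block} is a finite set $B\subset\Q[x]$ of at least two polynomials of
degree at most 1 whose coefficients of $x$ are distinct. We say that $x_0\in\Q$
is {\em even} for $B$ if all the fibres of the map $B\to\Q$, $h\mapsto h(x_0)$,
have even cardinality.

\begin{lem}\label{l:blocks}
Let $r\geq0$ and $g\geq\max(2,3r^3)$. There are blocks $B_1,B_2,B_3$ with
$|B_1|+|B_2|+|B_3|=2g+2$ such that exactly $r$ rational numbers are even for all
three of them.
\end{lem}
{\em Proof.} For $r=0$ take $B_1=\{0,x\}$, $B_2=\{0,x-1\}$ and any block $B_3$ of
size $2g-2$.

Let $r\geq1$. Let $N$ be the power of 2 with $r\leq N<2r$, and let $D=r(r-1)/2$.
In $\F_2[X,Y]$ write
$$f=(1+X)^{N-r}\prod_{j=0}^{r-1}(1+XY^j)=\sum_{a=0}^Np_a(Y)X^a.$$
Here $p_0=1$ and $p_N=Y^D$. Since $f(X,1)=1+X^N$, for $0<a<N$ we have
$p_a=(1+Y)\tilde p_a$ with $\deg\tilde p_a<D$. Let $w\leq(N-1)D$ be the total
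number of monomials in the $\tilde p_a$. For $n\geq\max(D,1)$ the polynomial
$$f_n=(1+Y+\ldots+Y^{n-1})f$$
has exactly $2n+2w$ monomials, because its coefficient of $X^a$ for $0<a<N$ is
$(1+Y^n)\tilde p_a$. To each monomial $X^aY^b$ of $f_n$ attach the polynomial
$$h_{a,b}(x)=\big(a+(N+1)b\big)x+b.$$
As $0\leq a\leq N$, these polynomials form a block $B(n)$ of size $2n+2w$.

For $x_0\in\Q$ the map $(a,b)\mapsto h_{a,b}(x_0)$ is a homomorphism
$\Z^2\to\Q$. It induces a homomorphism from $\F_2[X,Y]$ to the group algebra of
the additive group $\Q$ over $\F_2$, which is an integral domain. The number
$x_0$ is even for $B(n)$ if and only if $f_n$ goes to zero. The factor $1+XY^j$
goes to zero exactly when $x_0=-j/(1+(N+1)j)$. If $n$ is odd, then
$1+Y+\ldots+Y^{n-1}$ does not go to zero, having an odd number of terms. Hence
these $r$ distinct numbers are even for every $B(n)$, and no others are even when
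$n$ is odd.

Let $n_0$ be the odd element of $\{D,D+1\}$, and let $n_1=g+1-3w-2n_0$. Then
$$3w+3(D+1)\leq3(ND+1)\leq3r^3\leq g,$$
so $n_1\geq D+1$. Take $B_1=B_2=B(n_0)$ and $B_3=B(n_1)$. $\Box$

\medskip

Choose a partition $I=I_1\sqcup I_2\sqcup I_3$ and write
$B_s=\{h_i^0\mid i\in I_s\}$. We move the three blocks independently, using nine
parameters $\alpha_s,\beta_s,\gamma_s$:
$$h_i(x)=\gamma_sh_i^0(x)+\alpha_sx+\beta_s=a_ix+b_i\qquad(i\in I_s).$$
Let $\ell_i$ be the line $t=h_i(x)$. Let $E\subset\Q$ be the finite set of roots
of the $h_i^0-h_j^0$, where $i\neq j$ lie in the same $I_s$. Call a pair
$\{i,j\}$ {\em mixed} if $i$ and $j$ lie in different sets $I_s$. Let
$\Delta_{ijl}$ be the determinant with rows $(1,a_i,b_i)$, $(1,a_j,b_j)$,
$(1,a_l,b_l)$. If $i\neq l$ lie in the same $I_s$ and $x_0\in E$ is the root of
$h_i^0-h_l^0$, then
\begin{equation}
\Delta_{ijl}=\pm(a_i-a_l)\big(h_i(x_0)-h_j(x_0)\big).\label{factor}
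\end{equation}

Consider the following polynomials in the parameters:

\smallskip

(A) the $a_i$, and the $a_i-a_j$ for $i\neq j$;

(B) the $h_i(x_0)-h_j(x_0)$, for $\{i,j\}$ mixed and $x_0\in E$;

(C) the $\Delta_{ijl}$, for $(i,j,l)\in I_1\times I_2\times I_3$.

\smallskip

\noindent Those in (A) are non-zero linear forms not involving the $\beta_s$, and
$a_1$ is proportional to no other one. For $i\in I_s$ and $j\in I_{s'}$ the
polynomial in (B) is
$$\gamma_sh_i^0(x_0)-\gamma_{s'}h_j^0(x_0)+(\alpha_s-\alpha_{s'})x_0
+\beta_s-\beta_{s'}.$$
If two of these are proportional, they are equal up to sign, and have the same
$\{s,s'\}$ and the same $x_0$. A polynomial in (C) is a split quadratic form of
rank 4. Its radical is given by $h_i=h_j=h_l$, and this subspace determines
$(i,j,l)$. So no two polynomials in (C) are proportional.

\begin{lem}\label{l:param}
The parameters can be given values in $\Q$ with the following properties.

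\smallskip

\noindent{\rm (i)} None of the polynomials in (A), (B), (C) vanishes, and
distinct singular points of $\bigcup\ell_i$ have distinct $t$-coordinates.

\noindent{\rm (ii)} Let $\Phi$ be $a_1$ or a polynomial in (B) or (C). There is a
finite place $v_\Phi$ of $k$ at which $\Phi$ has valuation $1$, and at which all
the polynomials in (A), (B), (C) not proportional to $\Phi$ are units.
\end{lem}
{\em Proof.} Where the listed polynomials do not vanish, (\ref{factor}) shows that
the singular points are the crossings within each block, together with one double
point for each mixed pair. Thus (i) is a Zariski open condition. It can be
satisfied, because adding the same $\alpha$ to all the $\alpha_s$ moves the
arrangement by $(x,t)\mapsto(x,t+\alpha x)$.

Rational points are Zariski dense on the irreducible hypersurface $\Phi=0$. Choose
a smooth one at which none of the listed polynomials not proportional to $\Phi$
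vanishes. Move it by $p$ times a fixed transversal integer vector, where $p$ is a
large prime unramified in $k$. This gives (ii) at a place over $p$, and the
property persists in a $p$-adic neighbourhood. Use different primes for different
$\Phi$, and apply weak approximation. $\Box$

\medskip

\noindent{\em Proof of Proposition} \ref{p:family}. Fix the parameters as in Lemma
\ref{l:param}. The curve (\ref{pencil}) has the form (\ref{curve}) with
$$e_i(t)=(t-b_i)/a_i,\qquad d=\prod_ia_i.$$
The place $v_{a_1}$ shows that $d\notin k^{*2}$. The elements of $\Sigma$ are the
$t$-coordinates of the singular points of the arrangement. At each of them there
is just one cluster with more than one element, formed by the lines through the
singular point. This cluster is a mixed pair or lies in one $I_s$, so (a) holds.
For a mixed pair write $\ell_i\cap\ell_j=(x_{ij},\tau_{ij})$. Then $\tau_{ij}$ is
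nodal with pair $\{i,j\}$, so (b) holds. We write $\rho_{ij}=\rho_{\tau_{ij}}$.

Let $x_1,\ldots,x_r\in E$ be the numbers that are even for all three blocks. The
right hand side of (\ref{pencil}) at $x=x_m$ is a square in $\Q[t]$, which gives a
point $P_m$. We have
$$\kappa(P_m)=\big((h_l(x_m)-t)/a_l\big)_{l\in I}.$$
For each singular point $(x_m,\tau)$ the vector of orders of $\kappa(P_m)$ at
$\tau$ is the indicator vector of the cluster, which has even size. All other
orders at points of the affine line are zero. Hence $\kappa(P_m)\in\cG$, and
$\rho_{ij}(\kappa(P_m))=(x_m-x_{ij})^2=1$ for every mixed pair.

Let us prove (2). The group $\kappa(\Lambda)$ consists of the products
\begin{equation}
\prod_{l\in I}\kappa(Q_l)^{u_l}\prod_{m=1}^r\kappa(P_m)^{\varepsilon_m},
\label{product}
\end{equation}
where $(u,\varepsilon)\in\F_2^I\times\F_2^r$ has even weight. Such pairs form a
space of dimension $2g+1+r$. Suppose that every $n_\tau$ vanishes on
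(\ref{product}). At $\tau_{ij}$ this says that $u_i=u_j$, so $u$ is constant.
Since $\sum_{l\in I}z_\tau(l)=0$ for all $\tau$, it follows that $\varepsilon=0$.
So the kernel has dimension at most 1, and (2) follows.

To prove (1) take $\delta\in\cG$ with $\rho_{ij}(\delta)=1$ for all mixed pairs.
This property is preserved under multiplication by any $\kappa(Q_l)$ or
$\kappa(P_m)$. We use these multiplications to simplify $\delta$ in two steps.

For a mixed pair let $\Gamma_{ij}\in\F_2$ be the common order of $\delta_i$ and
$\delta_j$ at $\tau_{ij}$. Fix $(i,j,l)\in I_1\times I_2\times I_3$, and let $v$ be
the place attached to $\Delta_{ijl}$. For any mixed pair $\{i',j'\}$, and any third
index $l'$, the three numbers
$$e_{i'}(\tau_{i'j'})-e_{l'}(\tau_{i'j'}),\qquad
\tau_{i'j'}-t(\ell_{i'}\cap\ell_{l'}),\qquad
\tau_{i'j'}-t(\ell_{j'}\cap\ell_{l'})$$
are equal to $\pm\Delta_{i'j'l'}$ up to factors from (A) and their inverses. By
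(\ref{factor}) they have valuation 1 at $v$ if $\{i',j',l'\}=\{i,j,l\}$, and
valuation 0 otherwise. Now $\delta_{i'}$ can have odd order at $\tau\in\Sigma$ only
if the singular point over $\tau$ lies on $\ell_{i'}$. So (\ref{rho}) gives,
modulo 2,
$$\val_v\,\rho_{i'j'}(\delta)=\val_v(c_{i'})+\val_v(c_{j'})
\qquad\text{if }\{i',j'\}\not\subset\{i,j,l\},$$
$$\val_v\,\rho_{ij}(\delta)=\val_v(c_i)+\val_v(c_j)
+\Gamma_{il}+\Gamma_{jl}+\Gamma_{ij}.$$
Every $I_s$ has at least two elements, so the first formula shows that all the
entries of $c$ have valuations of the same parity. The second then gives
$\Gamma_{ij}+\Gamma_{il}+\Gamma_{jl}=0$.

Fix $l_0\in I_3$ and put $u_i=\Gamma_{il_0}$ for $i\in I_1\cup I_2$. For $l\in I_3$
the relations just proved show that $\Gamma_{il}+u_i$ is independent of
$i\in I_1\cup I_2$; call it $u_l$. Then $\Gamma_{ij}=u_i+u_j$ for all mixed pairs.
After multiplying $\delta$ by $\prod_l\kappa(Q_l)^{u_l}$ we can assume that all the
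$\Gamma_{ij}$ are zero. Thus
$$\delta_i=c_i\prod_{x_0\in E}\big(t-h_i(x_0)\big)^{\epsilon_i(x_0)},
\qquad\epsilon_i(x_0)\in\F_2.$$

For the second step, note that
$\tau_{ij}-h_i(x_0)=a_i(h_j(x_0)-h_i(x_0))/(a_i-a_j)$. If $v$ is the place attached
to a polynomial in (B), we deduce that for every mixed pair
$$0=\val_v(c_i)+\val_v(c_j)+\sum_{x_0\in E}
\big(\epsilon_i(x_0)+\epsilon_j(x_0)\big)\,\val_v\big(h_i(x_0)-h_j(x_0)\big)$$
in $\F_2$. That polynomial involves only two of the blocks, so the sum vanishes
whenever $i$ or $j$ belongs to the third. Hence, once again, the valuations of all
the entries of $c$ have the same parity. Taking for $v$ the place attached to
$h_i(x_0)-h_j(x_0)$ we get $\epsilon_i(x_0)=\epsilon_j(x_0)$. Therefore
$\epsilon_i(x_0)$ does not depend on $i\in I$.

If this common value is 1, then $x_0$ is even for all three blocks, because every
$n_\tau$ has even weight. So $x_0$ is one of the $x_m$. After multiplying by the
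corresponding vectors $\kappa(P_m)$ we have $\delta=c$. Now $c_ic_j=1$ for all mixed
pairs, so the entries of $c$ are equal.

We have shown that the original $\delta$ is a diagonal constant times a product
(\ref{product}), for some $(u,\varepsilon)$. If $\delta\in\cS$, then the product of
its entries is 1. Since $d\notin k^{*2}$, the weight of $(u,\varepsilon)$ is even.
This proves (1). $\Box$

\section{Local images of the Kummer map}\label{local}

We return to the setting of Theorem \ref{t:main}. We are free to enlarge $S$,
taking $U_v=k_v$ at the new places. So we assume from now on that:

\smallskip

$S$ contains the Archimedean places and the places over 2;

the ring $\cO_S$ is principal, and contains $\Sigma$ and the coefficients of the
$e_i$;

$d$, the leading coefficients of the $e_i-e_j$ for $i\neq j$, and the differences
of distinct elements of $\Sigma$ lie in $\cO_S^*$.

\smallskip

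Hilbert symbols $(a,b)_v$ take values in $\F_2$. For $v\notin S$ and a $v$-adic unit
$a$, let $[a]_v\in\F_2$ be zero if and only if $a$ is a square in $k_v$. The local
Tate pairing on $H(k_v)$ is
$$\langle\xi,\xi'\rangle_v=\sum_{i\in I}(\xi_i,\xi_i')_v.$$
For $t_v\in k_v\setminus\Sigma$ let $W_v(t_v)\subset H(k_v)$ be the Kummer image of
$J_{t_v}(k_v)$. By local duality it is its own orthogonal complement
\cite[Ch. I, \S3]{Mil}. For finite $v$ the valuation induces a map
$\val_v:H(k_v)\to M$.

\begin{lem}\label{l:const}
The subgroup $W_v(t_v)$ is a locally constant function of $t_v$. If $v\notin S$ and
$\val_v(t_v-\tau)\leq0$ for all $\tau\in\Sigma$, then $W_v(t_v)$ is the kernel of
$\val_v$.
\end{lem}
{\em Proof.} The finite group $W_v(t_v)$ is the image of finitely many divisors
supported on affine points with $y\neq0$. If $t_v'$ is close to $t_v$, then
$C_{t_v'}$ has points with the same $x$-coordinates over the same fields, and the
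square classes of the $x-e_l$ do not change. So $W_v(t_v)\subset W_v(t_v')$, and the
two groups have the same order.

In the second statement the curve has good reduction. This is clear if $t_v$ is
integral, and otherwise follows on replacing $(x,y)$ by $(t_vx,t_v^{g+1}y)$. Since
$v$ is odd, the Kummer image is the unramified subgroup. $\Box$

\medskip

To describe the remaining places we extend (\ref{rho}) to all $\tau\in\Sigma$. By
(a) there is a cluster $\{l\}$ at $\tau$, and $n_\tau(\kappa(Q_i-Q_l))=z_\tau(i)$. So
we can fix a homomorphism $\Theta_\tau$ from $R_\tau$ to the group generated by the
$\kappa(Q_i-Q_l)$ such that $n_\tau(\Theta_\tau(z))=z$. For $\delta\in\cG$ all the
entries of $\delta'=\delta\,\Theta_\tau(n_\tau(\delta))$ have even order at $\tau$.
Define
$$\rho_\tau(\delta,z)=\prod_{i\in I}\delta_i'(\tau)^{z_i}\ \in\ k^*/k^{*2}
\qquad(z\in R_\tau).$$
This is a homomorphism in each variable. It is represented by a unit at every
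$v\notin S$ where the entries of $c$ are units. If $\tau$ is nodal with pair
$\{i,j\}$, then $R_\tau$ has a single non-zero element $z_\tau$. In this case we take
$\Theta_\tau(z_\tau)=\kappa(Q_i-Q_l)$, so that
$\rho_\tau(\delta,z_\tau)=\rho_\tau(\delta)$.

\begin{lem}\label{l:bad}
Let $v\notin S$ and $\tau\in\Sigma$, and suppose that $\val_v(t_v-\tau)=1$.

\smallskip

\noindent{\rm (i)} We have $\val_v(W_v(t_v))=R_\tau$.

\noindent{\rm (ii)} Let $\delta\in\cG$ be such that $\prod_i\delta_i=1$ and the
entries of $c$ are units at $v$. Then for all $\xi\in W_v(t_v)$ we have
$$\langle\delta(t_v),\xi\rangle_v=[\rho_\tau(\delta,\val_v\,\xi)]_v.$$
In particular, $\delta(t_v)\in W_v(t_v)$ if and only if
$[\rho_\tau(\delta,z)]_v=0$ for all $z\in R_\tau$.
\end{lem}
{\em Proof.} Write $e_i$ for $e_i(t_v)$. These elements are integral. For $i\neq j$
the valuation of $e_i-e_j$ is 1 if $i$ and $j$ lie in the same cluster at $\tau$, and
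0 otherwise.

(i) The classes $\Theta_\tau(z)(t_v)$ come from 2-torsion points, so $R_\tau$ is
contained in $\val_v(W_v(t_v))$. Conversely, let $(x,y)$, $y\neq0$, be a point over a
finite extension $F$ of $k_v$. It is enough to show that the vector
$(\val_F(x-e_l))_{l\in I}$, taken modulo 2, is constant or lies in $R_\tau$. By
(\ref{curve}) it has even weight. If $x$ is not integral, it is constant. Otherwise
choose $i$ with $\val_F(x-e_i)$ maximal, and let $Z$ be the cluster of $i$. The vector
vanishes outside $Z$. For $l\in Z\setminus\{i\}$ we have
$$\val_F(x-e_l)=\min\big(\val_F(x-e_i),\,\val_F(e_i-e_l)\big),$$
which does not depend on $l$. A vector of even weight that is supported on $Z$ and
constant on $Z\setminus\{i\}$ is a multiple of $z_\tau(i)$.

(ii) Since $W_v(t_v)$ is isotropic, we can replace $\delta$ by $\delta'$. Each
$\delta_i'(t_v)$ is represented by a unit congruent to $\delta_i'(\tau)$. Hence
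$(\delta_i'(t_v),\xi_i)_v=\val_v(\xi_i)\,[\delta_i'(\tau)]_v$, and summing over $i$
gives the formula. The last assertion follows from (i), because $W_v(t_v)$ is its own
orthogonal complement. $\Box$

\section{Auxiliary primes}\label{aux}

We shall take $t_0=\lambda/\mu$, where $(\lambda,\mu)$ approximates local data
$(\lambda_v,\mu_v)$ at finitely many places. In this section we choose these data. We
specify $t_v\notin\Sigma$ and $\mu_v\neq0$, and we put
$$\lambda_v=t_v\mu_v,\qquad L_{\tau,v}=\lambda_v-\tau\mu_v,\qquad W_v=W_v(t_v).$$
For $v\in S$ take any $t_v\in U_v\setminus\Sigma$, and $\mu_v=1$.

A vector whose entries are products of the numbers $\lambda-\tau\mu$ need not be a
function of $\lambda/\mu$, even modulo squares and scalars. The first set of auxiliary
primes excludes such vectors from the Selmer group.

Run through the nodal points $\sigma\in\Sigma$ in some order. By Dirichlet's theorem
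for ray classes, we can choose a new principal prime $\q_\sigma=(q_\sigma)\notin S$
such that $q_\sigma$ is a square at the places of $S$ and at the primes chosen earlier.
By the product formula, all $S$-units and all the earlier $q_{\sigma'}$ are squares at
$\q_\sigma$. At $v=\q_\sigma$ take $t_v=\sigma+q_\sigma$, and let $\mu_v$ be a unit
which is not a square. Let $T_0$ be the union of $S$ and the set of these primes.

\begin{lem}\label{l:even}
Let $c\in M\otimes\cO_{T_0}^*/\cO_{T_0}^{*2}$, and let $n_\tau\in R_\tau$ for
$\tau\in\Sigma$. Suppose that $\xi_v=c\prod_\tau L_{\tau,v}^{n_\tau}$ lies in $W_v$ for
all $v\in T_0$. Then the vector $\sum_\tau n_\tau\in\F_2^I$ is constant.
\end{lem}
{\em Proof.} Let $\sigma$ be nodal, and put $\eta=q_\sigma^{z_\sigma}\in H(k)$. This
class is trivial at the places of $T_0$ other than $\q_\sigma$. At $v=\q_\sigma$ it
equals $\Theta_\sigma(z_\sigma)(t_v)$, because the $S$-units are squares there. So
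$\eta\in W_v$ for all $v\in T_0$.

At $v=\q_\sigma$ we have $L_{\sigma,v}=q_\sigma\mu_v$, and $L_{\tau,v}$ is $\mu_v$ times
a square for $\tau\neq\sigma$. As $-1$ is a square at $v$, we obtain
$(L_{\tau,v},q_\sigma)_v=1$ for every $\tau\in\Sigma$. The product formula gives
$\sum_{v\in T_0}\langle c,\eta\rangle_v=0$. Therefore
$$0=\sum_{v\in T_0}\langle\xi_v,\eta\rangle_v
=\Big(\sum_{\tau\in\Sigma}n_\tau\Big)\cdot z_\sigma.$$
Thus $\sum_\tau n_\tau$ takes equal values at the two ends of each edge of the graph in
(b). $\Box$

\medskip

If $\delta\in\cG$ has $\prod_i\delta_i=1$ and $\sum_\tau n_\tau$ is constant, then over
any extension $F$ of $k$ we have
\begin{equation}
\delta(\lambda/\mu)=c\prod_\tau(\lambda-\tau\mu)^{n_\tau}\quad\text{in }H(F),
\label{homog}
\end{equation}
since the two sides differ by a diagonal vector.

Let $\cV$ be the finite group of all $\delta\in\cG$ such that the entries of $c$ are
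represented by $T_0$-units, $\prod_i\delta_i=1$, the vector $\sum_\tau n_\tau$ is
constant, and
\begin{equation}
\delta(t_v)\in W_v\quad\text{for all }v\in T_0,\label{V1}
\end{equation}
\begin{equation}
\sum_{v\in T_0}\big(\rho_\tau(\delta,z),L_{\tau,v}\big)_v=0
\quad\text{for all }\tau\in\Sigma,\ z\in R_\tau.\label{V2}
\end{equation}
The second set of auxiliary primes cuts $\cV$ down to $\cV\cap\cS$.

For $\tau$ nodal and a prime $w\notin T_0$ consider the linear form
$\delta\mapsto[\rho_\tau(\delta)]_w$ on $\cV$. By Chebotarev's theorem the common kernel
of all these forms is $\cV\cap\cS$, and each of them arises from infinitely many $w$. So
there are nodal points $\tau_1,\ldots,\tau_s$, not necessarily distinct, and distinct
primes $w_1,\ldots,w_s\notin T_0$ such that the forms
$$\chi_j(\delta)=[\rho_{\tau_j}(\delta)]_{w_j},\qquad j=1,\ldots,s,$$
are linearly independent on $\cV$ and have common kernel $\cV\cap\cS$. At $v=w_j$ take
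$\mu_v=1$ and any $t_v$ with $\val_v(t_v-\tau_j)=1$. Put
$T=T_0\cup\{w_1,\ldots,w_s\}$.

\section{Proof of Theorem \ref{t:main}}\label{proof}

We use the following form of Kai's theorem \cite[\S13]{Kai}. For $k=\Q$ see
\cite[Prop. 1.2]{HSW}.

\begin{theo}[Kai]\label{t:kai}
Let $T$ be a finite set of places of $k$ containing the Archimedean places, and let
$\Sigma\subset\cO_T$ be a finite set. Let $(\lambda_v,\mu_v)\in k_v^2$ be non-zero
vectors, for $v\in T$. Then there are $\lambda,\mu\in\cO_T$ such that

\smallskip

\noindent{\rm (i)} $(\lambda,\mu)$ is as close as we wish to $(\lambda_v,\mu_v)$ for each
finite $v\in T$;

\noindent{\rm (ii)} a positive real multiple of $(\lambda,\mu)$ is as close as we wish to
$(\lambda_v,\mu_v)$ for each Archimedean $v$;

\noindent{\rm (iii)} the elements $\lambda-\tau\mu$, $\tau\in\Sigma$, generate distinct
non-zero prime ideals of $\cO_T$.
\end{theo}

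Apply this to the data of Section \ref{aux}. Put $t_0=\lambda/\mu$ and
$L_\tau=\lambda-\tau\mu$, and let $\p_\tau$ be the prime generated by $L_\tau$. By Lemma
\ref{l:const} we can take the approximation so close that the following holds for all
$v\in T$: we have $W_v(t_0)=W_v$, and the quotients $\mu/\mu_v$ and $L_\tau/L_{\tau,v}$ are
squares in $k_v$, and units if $v$ is finite. We can also ensure that $t_0\in U_v$ for
$v\in S$.

The set $\Sigma$ has at least two elements and the $\p_\tau$ are distinct, so $\mu$ is a
unit at each $\p_\tau$. This gives part (ii) of Theorem \ref{t:main}. At every other place
$v\notin T$ we have $\val_v(t_0-\tau)\leq0$ for all $\tau$, so $W_v(t_0)$ is the kernel of
$\val_v$. For $u\in\cO_{T_0}^*$ the product formula for the symbols $(u,L_\tau)_v$ reads
\begin{equation}
[u]_{\p_\tau}=\sum_{v\in T_0}(u,L_{\tau,v})_v+\sum_{j:\,\tau_j=\tau}[u]_{w_j}.
\label{recip}
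\end{equation}

\begin{prop}\label{p:core}
Each $\xi\in\Sel(J_{t_0})$ is the class of $\delta(t_0)$ for some $\delta\in\cV\cap\cS$.
\end{prop}
{\em Proof.} The class $\xi$ is unramified away from $T$ and the primes $\p_\tau$. By Lemma
\ref{l:bad} (i) we have $n_\tau:=\val_{\p_\tau}(\xi)\in R_\tau$. Since $\cO_T$ is principal,
$$\xi=c\prod_{\tau\in\Sigma}L_\tau^{n_\tau}\qquad\text{with}\quad
c\in M\otimes\cO_T^*/\cO_T^{*2}.$$
The same lemma at $w_j$ shows that $\val_{w_j}(\xi)=\val_{w_j}(c)+n_{\tau_j}$ lies in
$R_{\tau_j}$. Hence $\val_{w_j}(c)=m_jz_{\tau_j}$ for some $m_j\in\F_2$.

We claim that all the $m_j$ are zero. Take $\beta\in\cV$. The sum of
$\langle\beta(t_0),\xi\rangle_v$ over all places is zero. The places of $T_0$ contribute
nothing, by (\ref{V1}). Nor do the places outside $T$ other than the $\p_\tau$, because
$\beta(t_0)$ is unramified there by (\ref{homog}). So Lemma \ref{l:bad} (ii) gives
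$$\sum_{\tau\in\Sigma}[\rho_\tau(\beta,n_\tau)]_{\p_\tau}
+\sum_{j=1}^s[\rho_{\tau_j}(\beta,n_{\tau_j}+m_jz_{\tau_j})]_{w_j}=0.$$
By (\ref{recip}) and (\ref{V2}) the first sum equals
$\sum_j[\rho_{\tau_j}(\beta,n_{\tau_j})]_{w_j}$. What remains is
$\sum_jm_j\chi_j(\beta)=0$. This holds for all $\beta\in\cV$, and the $\chi_j$ are linearly
independent, so the claim follows.

As $\cO_{T_0}$ is principal, $c$ is represented by a vector of $T_0$-units whose product is a
square. Define $\delta\in\cG$ by (\ref{delta}), using this vector and the $n_\tau$. Then
$\prod_i\delta_i=1$, and $\sum_\tau n_\tau$ is constant by Lemma \ref{l:even}. By
(\ref{homog}) we have $\xi=\delta(t_0)$.

It remains to translate the local conditions on $\xi$. At the places of $T_0$ they give
(\ref{V1}). At $w_j$, by Lemma \ref{l:bad} (ii), they give
$[\rho_{\tau_j}(\delta)]_{w_j}=0$. At $\p_\tau$ they give
$[\rho_\tau(\delta,z)]_{\p_\tau}=0$ for all $z\in R_\tau$. Substituting the last two
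equalities into (\ref{recip}) we obtain (\ref{V2}). Thus $\delta\in\cV$, and
$\chi_j(\delta)=0$ for all $j$. Hence $\delta\in\cS$. $\Box$

\medskip

\noindent{\em End of proof of Theorem} \ref{t:main}. Only (iii) remains. Let $\tau$ be nodal
with pair $\{i,j\}$. Modulo $\p_\tau$ the curve $C_{t_0}$ is geometrically irreducible with a
single node. So $J_{t_0}$ has semistable reduction of toric rank 1.

Since $e_i(t_0)-e_j(t_0)$ has valuation 1, blowing up the node gives a regular model, on which
$Q_i$ and $Q_j$ both meet the exceptional conic. The line bundle of $Q_i-Q_j$ is then trivial
on each geometric component of the special fibre. Therefore $Q_i-Q_j=z_\tau$ is the point of
order 2 that reduces into the torus.

Let $V$ be the rational 2-adic Tate module of $J_{t_0}$, with its Weil pairing $\omega$. Choose
a place of $\bar k$ over $\p_\tau$, and let $\nu_\tau$ generate the toric part of the integral
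Tate module at this place. We have just seen that $\nu_\tau$ reduces to $z_\tau$ modulo 2. By
\cite[Exp. IX]{SGA}, some element of the inertia group acts on $V$ as a transvection
$$u\longmapsto u+b\,\omega(u,\nu_\tau)\,\nu_\tau,\qquad b\neq0.$$

An endomorphism $\varphi$ of $(J_{t_0})_{\bar k}$ is defined over a finite extension of $k$, so
it commutes with a positive power of this transvection. Hence there is an
$f_\tau\in\Q_2$ such that $\varphi\nu_\tau=f_\tau\nu_\tau$ and
$\omega(\varphi u,\nu_\tau)=f_\tau\,\omega(u,\nu_\tau)$ for all $u\in V$. If the pairs of two
nodal points $\tau$ and $\sigma$ have exactly one element in common, then
$z_\sigma\cdot z_\tau=1$, so $\omega(\nu_\sigma,\nu_\tau)\neq0$. Taking $u=\nu_\sigma$ we get
$f_\sigma=f_\tau$. By (b) all the $f_\tau$ are therefore equal. Also by (b), the $z_\tau$ span
$M$, so the $\nu_\tau$ span $V$. Thus $\varphi$ acts on $V$ as a scalar. Since
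$\End((J_{t_0})_{\bar k})\otimes\Q_2$ embeds into $\End(V)$, we conclude that
$\End((J_{t_0})_{\bar k})=\Z$. $\Box$

\begin{thebibliography}{99}

\bibitem{CS} J.-L. Colliot-Th\'el\`ene and A.N. Skorobogatov. Hasse principles from BSD for
small Selmer corank. arXiv:2612.02859.

\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, A.N. Skorobogatov and P. Swinnerton-Dyer. Hasse
principle for pencils of curves of genus one whose Jacobians have rational 2-division points.
{\em Invent. Math.} {\bf 134} (1998), 579--650.

\bibitem{SGA} A. Grothendieck. {\em Groupes de monodromie en g\'eom\'etrie alg\'ebrique}
(SGA 7 I). Lecture Notes in Math. {\bf 288}, Springer, 1972.

\bibitem{HT} L. Hajdu and R. Tijdeman. Algebraic aspects of discrete tomography.
{\em J. reine angew. Math.} {\bf 534} (2001), 119--128.

\bibitem{HS} Y. Harpaz and A.N. Skorobogatov. Hasse principle for generalised Kummer
varieties. arXiv:1504.02343.

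\bibitem{HSW} Y. Harpaz, A.N. Skorobogatov and O. Wittenberg. The Hardy--Littlewood conjecture
and rational points. {\em Compos. Math.} {\bf 150} (2014), 2095--2111.

\bibitem{Kai} W. Kai. Linear patterns of prime elements in number fields. arXiv:2306.16983.

\bibitem{KM} P. Koymans and A. Morgan. Constructing Jacobians of rank 1. Preprint, 2025.

\bibitem{KP1} P. Koymans and C. Pagano. Hilbert's tenth problem via additive combinatorics.
arXiv:2412.01768.

\bibitem{KP2} P. Koymans and C. Pagano. Elliptic curves of rank one over every number field.
Preprint, 2025.

\bibitem{MR} B. Mazur and K. Rubin. Ranks of twists of elliptic curves and Hilbert's tenth
problem. {\em Invent. Math.} {\bf 181} (2010), 541--575.

\bibitem{Mil} J.S. Milne. {\em Arithmetic duality theorems.} Second edition, 2006.

\bibitem{PS} B. Poonen and E.F. Schaefer. Explicit descent for Jacobians of cyclic covers of
the projective line. {\em J. reine angew. Math.} {\bf 488} (1997), 141--188.

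\bibitem{Sh} T. Shioda. Constructing curves with high rank via symmetry.
{\em Amer. J. Math.} {\bf 120} (1998), 551--566.

\bibitem{Sil} J.H. Silverman. Heights and the specialization map for families of abelian
varieties. {\em J. reine angew. Math.} {\bf 342} (1983), 197--211.

\bibitem{SD} P. Swinnerton-Dyer. Rational points on certain intersections of two quadrics. In:
{\em Abelian varieties} (Egloffstein, 1993), de Gruyter, 1995, 273--292.

\bibitem{Z1} D. Zywina. Rank one elliptic curves and rank stability. Preprint, 2025.

\bibitem{Z2} D. Zywina. On the infinitude of elliptic curves over a number field with
prescribed small rank. Preprint, 2026.

\end{thebibliography}

\end{document}
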